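\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp Quasimode Bounds]{Sharp Quasimode Bounds for Analytic Hamiltonians in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quasimodes, spectral projection, oscillatory integrals, Newton polygon}

\begin{abstract}
We determine the exact order of the largest $L^q$ norm, $2\le q<\infty$, of an $O(h)$ quasimode for every real-analytic semiclassical Hamiltonian in two dimensions whose turning points are nondegenerate. No curvature or finite type assumption is made, and there is no loss at any critical exponent. The answer is given by a Newton polygon formed from the derivatives of the curvature along two vector fields. Sogge's $L^6$ bound and the endpoint $L^{10/3}$ bound for the Hermite operator correspond to the vertices $(1,2)$ and $(3,2)$. We also obtain sharp spectral cluster bounds for elliptic operators with analytic principal symbol on compact surfaces. The main step is a Carleson--Sj\"olin--H\"ormander theorem without a curvature condition, which is exact from $L^r$ to $L^q$ for all $r<q$.
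\end{abstract}

\maketitle

\section{Introduction}

Let $P=\Op(p)$ be the semiclassical Weyl quantization on $\R^2$ of a real symbol $p(z,\zeta)$, and let $\Sigma=\{p=0\}$. We work in a compact part of phase space, so we may assume that $p$ and all its derivatives are bounded. For $\chi\in C_c^\infty(\R^4)$, set
\[
N_q(\chi,h)=\sup\big\{\|\Op(\chi)u\|_q:\ \|u\|_2+h^{-1}\|Pu\|_2\le1\big\}.
\]
This quantity controls the $L^q$ norms of eigenfunctions and spectral clusters. Koch, Tataru and Zworski \cite[Section 1]{KTZ} posed the general problem of finding its growth as $h\to0$ in terms of $p$.

\subsection{Background and the main result}
Two cases have been studied extensively. In the first, the curves $\{\zeta:p(z,\zeta)=0\}$ are regular and have nonzero curvature. The critical estimate is then $N_6\lesssim h^{-1/6}$. This is due to Sogge \cite{So88} for the Laplacian; see \cite{SS,KTZ} for general symbols.

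The second case is that of a \emph{turning point}, that is, a point of $\Sigma$ where $p_\zeta=0$, with $p_z\ne0$ and $p_{\zeta\zeta}$ positive definite. Here $N_{10/3}\lesssim h^{-1/10}$ was proved up to a logarithm in \cite{KT,KTZ}. For the Hermite operator $-\Delta+|z|^2$, with spectral projections $\Pi_\la$, the logarithm was recently removed by Jeong, Lee and Ryu \cite{JLR2} and, independently, by Xie and Zhang \cite{XZ}:
\begin{equation}\label{hermite}
\|\Pi_\la\|_{L^2(\R^2)\to L^{10/3}(\R^2)}\lesssim\la^{-1/10}.
\end{equation}
The analogous bound in higher dimensions had been obtained in \cite{JLR1}.

We show that these two estimates are instances of one formula, which also covers arbitrary vanishing of the curvature. Define
\[
X=p_\zeta\cdot\partial_z-p_z\cdot\partial_\zeta,\qquad
Y=p_{\zeta_1}\partial_{\zeta_2}-p_{\zeta_2}\partial_{\zeta_1},\qquad
\kappa=p_{\zeta_1}Yp_{\zeta_2}-p_{\zeta_2}Yp_{\zeta_1}.
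\]
Both vector fields are tangent to $\Sigma$. The first generates the bicharacteristic flow. The second is tangent to the curves $\{\zeta:p(z,\zeta)=0\}$, whose curvature is $\kappa/|p_\zeta|^3$.

Call $(i,j)\in\mathbb N_0^2$ a \emph{type} of $w\in\Sigma$ if $W\kappa(w)\ne0$ for some product $W$ of $i$ factors $X$ and $j$ factors $Y$, in any order. Let $\Gamma(w)$ be the convex hull of the quadrants $(i+1,j+2)+[0,\infty)^2$, taken over all types. Finitely many types generate this polygon. For $A,B\ge0$, put
\begin{equation}\label{nu}
\nu_w(A,B)=\min\big\{\theta_1A+\theta_2B:\ \theta_1,\theta_2\ge0,\
(i+1)\theta_1+(j+2)\theta_2\ge1\text{ for all types}\big\}.
\end{equation}
This number depends only on $\Gamma(w)$, and it is zero if $w$ has no type.

A turning point is \emph{nondegenerate} if $\det p_{\zeta\zeta}\ne0$ and $\langle p_{\zeta\zeta}p_z,p_z\rangle\ne0$ there. The Hessian may be indefinite.

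\begin{thm}\label{main}
Let $p$ be real-analytic near $w\in\Sigma$. Suppose that $p_\zeta(w)\ne0$, or that $w$ is a nondegenerate turning point. Let $\chi$ be supported in a sufficiently small neighborhood of $w$ and equal to $1$ near $w$. Then, for $2\le q<\infty$ and small $h$,
\[
N_q(\chi,h)\sim h^{-\sigma_w(q)},\qquad
\sigma_w(q)=\frac12-\frac1q-\nu_w\Big(\frac1q,\frac12-\frac1q\Big).
\]
The upper bound does not require $\chi=1$ near $w$. In particular, every type $(i,j)$ of $w$ gives the endpoint estimate
\[
N_q(\chi,h)\lesssim h^{-\frac{j+1}{2(i+j+3)}},\qquad q=\frac{2(i+j+3)}{i+1}.
\]
\end{thm}

Type $(0,0)$ gives Sogge's estimate. A nondegenerate turning point has type $(2,0)$, which gives $N_{10/3}\lesssim h^{-1/10}$. Thus the theorem contains \eqref{hermite}, and for analytic symbols in two dimensions it removes the logarithm whose necessity was left open in \cite{KTZ}.

At an inflection point where $X\kappa$ and $Y\kappa$ are both nonzero, there are two critical exponents, $q=4$ and $q=8$, with bounds $h^{-1/8}$ and $h^{-1/4}$. Any finite number of critical exponents can occur, as the symbols $\zeta_1-\sum z_1^i\zeta_2^{j+2}$ show.

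\begin{cor}\label{clusters}
Let $L$ be a self-adjoint classical pseudodifferential operator of order one on a closed real-analytic surface. Suppose its principal symbol $L_1$ is positive and analytic off the zero section. For $2\le q<\infty$, let $\sigma(q)=\max_{w\in\Sigma}\sigma_w(q)$, computed for $p=L_1-1$. Then, for a sufficiently large fixed $C$ and all large $\la$,
\[
\|\mathbf 1_{[\la-C,\la+C]}(L)\|_{2\to q}\sim\la^{\sigma(q)}.
\]
\end{cor}

We do not treat degenerate turning points or higher dimensions. Some condition at turning points is needed for the formula to hold. For $p=z_1$ near $w=0$, the function $h^{-1}\psi(z/h)$ is a quasimode of $L^q$ norm comparable to $h^{-2(1/2-1/q)}$, as observed for $q=\infty$ in \cite{KTZ}.

\subsection{Oscillatory integrals with vanishing curvature}
Write $z=(t,x)$ and consider
\[
T_\la f(z)=\int_\R e^{i\la\phi(z,\eta)}b(z,\eta)f(\eta)\,d\eta,
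\]
where $\phi$ is real-valued and analytic near $0\in\R^3$, $\phi_{x\eta}(0)\ne0$, and $b\in C_c^\infty$. Set
\begin{equation}\label{fields}
v=-\phi_{t\eta}/\phi_{x\eta},\qquad X=\partial_t+v\partial_x,\qquad
Y=\partial_\eta,\qquad\kappa=v_\eta.
\end{equation}
Define the types, the polygon and the function $\nu$ at the origin as before. The next result is the main estimate of the paper.

\begin{thm}\label{osc}
Let $1\le r<q\le\infty$ and $q\ge r'$. If $b$ is supported sufficiently close to $0$ and $b(0)\ne0$, then for large $\la$
\begin{equation}\label{oscbound}
\|T_\la\|_{r\to q}\sim\la^{-\frac1q-\nu(\frac1q,\frac1{r'}-\frac1q)}.
\end{equation}
The upper bound is uniform for amplitudes bounded in $C^1$. If $\phi=\phi^0$ belongs to a family $\phi^\omega$ that is jointly analytic in $(z,\eta,\omega)$, $\omega\in\R^N$, then the same upper bound holds uniformly for small $\omega$.
\end{thm}

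In the remaining range $r<q<r'$, the norm is comparable to $\la^{-1/r'}$. This follows from the case $q=r'$, H\"older's inequality, and testing on an interval of length $c/\la$.

When $\kappa(0)\ne0$, Theorem \ref{osc} is the theorem of Carleson--Sj\"olin \cite{CS} and H\"ormander \cite{H}. For phases linear in $z$, it is the restriction theorem for curves of finite type \cite{So87}. Greenleaf and Seeger \cite{GS} proved $L^2$--$L^q$ estimates for operators with fold singularities. For operators from $\R$ to $\R$, the Newton polygon determines the decay by the work of Phong and Stein \cite{PS}; see also \cite{PSS}. Recent sharp results from $\R$ to $\R^2$, such as \cite{Xu,CLY}, concern phases of special form, which need not satisfy our rank condition.

Polygons built from two vector fields come from the theory of Radon transforms, in particular from Seeger \cite{Se} and Tao--Wright \cite{TW}. Theorem \ref{main} may be viewed as a counterpart of that theory for quasimodes.

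\subsection{Strategy of the proof}
The operator is decomposed by sharp cutoffs according to the sizes of $\kappa$ and its derivatives. These cutoffs are never differentiated, and no resolution of singularities is carried out.

\medskip\noindent\emph{Reduction to product sets.}
Since $r<q$, the argument of Christ and Kiselev \cite{CK} reduces each piece to product sets $G\times I$, where $I$ is an interval. By analyticity, $G$ splits into boundedly many cells in which any two points are joined by a monotone path.

\medskip\noindent\emph{Estimates for the localized pieces.}
Integration along these paths controls the kernel of $TT^*$. This gives an $L^2$ bound in terms of the time that a trajectory spends in $G$, and a bilinear bound in terms of $|\kappa|$. A broad--narrow inequality, as in Bourgain--Guth \cite{BG}, converts the second into a linear estimate without loss.

\medskip\noindent\emph{Summation.}
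The resulting estimates depend on three free parameters. Varying them makes all dyadic sums geometric, by the device of Bourgain \cite{B}.

\medskip\noindent\emph{Turning points.}
After the rescaling of Koch and Tataru \cite{KT}, each dyadic region satisfies the same $L^2$--$L^{10/3}$ bound. As in \cite{XZ}, we separate glancing from nonglancing trajectories. The glancing parts are orthogonal on the input side. We sum the other parts by applying Theorem \ref{osc} with $r$ on both sides of $2$.

\subsection*{Organization of the paper}
Section \ref{s:red} relates quasimodes to oscillatory integrals. Section \ref{s:geo} describes the sets on which $\kappa$ is small, and Section \ref{s:loc} proves the estimates on product sets. These are summed in Section \ref{s:sum}, which proves Theorem \ref{osc}. Turning points are treated in Section \ref{s:turn}, and the global consequences in Section \ref{s:end}.

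\subsection*{Notation}
We write $F\lesssim G$ if $F\le CG$, and $F\sim G$ if the reverse inequality also holds. Constants may depend on the analytic functions under consideration and on the Lebesgue exponents. They do not depend on $h$, $\la$, $\omega$, dyadic parameters or intervals. The concentric triple of an interval $I$ is denoted by $3I$.

\section{Reduction to oscillatory integral operators}\label{s:red}

\subsection{Invariance of the polygon}
Multiply each of $X,Y,\kappa$ by a nonvanishing function on $\Sigma$. By the Leibniz rule, each new expression $W\kappa$ of bidegree $(i,j)$ is a combination of old ones of bidegrees $(i',j')$ with $i'\le i$ and $j'\le j$, and conversely. Hence the polygon is unchanged.

It follows that $\Gamma(w)$ is invariant under multiplication of $p$ by a nonvanishing function, changes of the variable $z$, and translations $\zeta\mapsto\zeta+d\theta(z)$. Locally, the corresponding operations on $P$ and $u$ preserve $O(h)$ quasimodes and their $L^q$ norms up to constants.

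\begin{lem}\label{same}
Suppose that $\phi_{x\eta}(0)\ne0$, that $p(z,\phi_z(z,\eta))=0$, and that $p_\zeta\ne0$ at $w=(0,\phi_z(0))$. Then the polygon of $\phi$ at $0$ is $\Gamma(w)$.
\end{lem}

\begin{proof}
The map $(z,\eta)\mapsto(z,\phi_z)$ is a chart on $\Sigma$. Differentiation gives $p_\zeta\cdot\phi_{z\eta}=0$, so $p_\zeta=p_{\zeta_1}(1,v)$. The Hamilton field is tangent to the Lagrangian surfaces $\eta=\mathrm{const}$, and therefore equals $p_{\zeta_1}(\partial_t+v\partial_x)$. The field $Y$ is a nonvanishing multiple of $\partial_\eta$. Finally, the function $\kappa$ associated with $p$ equals $p_{\zeta_1}^2Yv$.
\end{proof}

\subsection{The parametrix}
Suppose that $w=0$ and $p=e\cdot(\zeta_1-a(t,x,\zeta_2))$ near $0$, with $e(0)\ne0$ and $a$ analytic. Let $\phi$ be the analytic solution of
\begin{equation}\label{eik}
\phi_t=a(t,x,\phi_x),\qquad\phi(0,x,\eta)=x\eta,
\end{equation}
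and put $\cE_bf=h^{-1/2}\int e^{i\phi/h}bf\,d\eta$. We use the standard construction in \cite[Sections 3--4]{KTZ} and \cite[Chapter 10]{Z} in the following form.

\begin{lem}\label{param}
{\rm(i)} Let $V$ be a small neighborhood of $0\in\R^3$, and let $\supp\chi$ be sufficiently close to $0$. There is a family $b=b_h$, bounded in $C_c^\infty(V)$, such that $\|u\|_2+h^{-1}\|Pu\|_2\le1$ implies
\[
\Op(\chi)u=\int_{-1}^1\mathbf 1_{\{t>t'\}}\cE_bf_{t'}\,dt'+O_{L^2}(h^\infty),
\qquad\int_{-1}^1\|f_{t'}\|_2\,dt'\lesssim1.
\]
{\rm(ii)} If $\chi=1$ near $0$ and $b\in C_c^\infty$ is supported sufficiently close to $0$, then $u=\cE_bf$ satisfies
\[
\|u\|_2+h^{-1}\|Pu\|_2\lesssim\|f\|_2,\qquad
\Op(\chi)u=u+O_{\mathcal S}(h^\infty)\|f\|_2.
\]
\end{lem}

\begin{proof}
Extend $a$ to a real compactly supported symbol. Let $U(t)$ be the unitary propagator of $hD_t-\Op(a)$ from time $0$. Multiplying $\Op(\chi)u$ by a cutoff in $t$ changes it by $O(h^\infty)$, and by ellipticity of $e$ the result $\tilde u$ solves $(hD_t-\Op(a))\tilde u=hF$ with $\|F\|_2\lesssim1$. Thus
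\[
\tilde u(t)=i\int_{-1}^tU(t)U(t')^{-1}F(t')\,dt'.
\]
Apply a slightly larger cutoff in $(t,x,hD_x)$. Its composition with $U(t)$ equals $\cE_b\mathcal F_h+O(h^\infty)$ by the WKB construction, where $\mathcal F_h$ is the unitary semiclassical Fourier transform. This proves (i). Part (ii) follows by applying $P$ and $\Op(\chi)$ under the integral sign and using \eqref{eik} and the $L^2$ boundedness of $\cE_b$.
\end{proof}

If $\tilde\chi\in C_c^\infty$ equals $1$ near $\supp\chi$, then $\Op(\tilde\chi)$ is $O(1)$ on $L^q$ and $O(h^{-1})$ from $L^2$ to $L^q$. Applying it to the identity in (i), we get
\begin{equation}\label{reduction}
N_q(\chi,h)\lesssim\|\cE_b\|_{2\to q}+O(h^\infty).
\end{equation}
Part (ii) gives the reverse inequality for a fixed amplitude with $b(0)\ne0$.

If $p_\zeta(w)\ne0$, we may assume that $w=0$ and $p_{\zeta_1}(0)\ne0$. The implicit function theorem then gives the factorization above. Hence Theorem \ref{osc} and Lemma \ref{same} imply Theorem \ref{main} in this case, for $q>2$. For $q=2$ the upper bound is trivial, and the example in Section \ref{s:lower} still applies.

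\section{Geometry of the sublevel sets of $\kappa$}\label{s:geo}

In this and the next two sections we use the notation \eqref{fields} and suppress the parameter $\omega$. Let $\cQ=[-c_0,c_0]^2$, $I_0=[-c_0,c_0]$ and $|\omega|\le c_0$, with $c_0$ sufficiently small. Put
\[
Tf(z)=\int_{I_0}e^{i\la\phi(z,\eta)}f(\eta)\,d\eta,\qquad z\in\cQ.
\]
Since $T_\la f=\int b_\eta(z,\eta')\,T(f\mathbf 1_{\{\eta>\eta'\}})\,d\eta'$, it suffices to prove the upper bounds for $T$. As $\phi_{x\eta}\ne0$, H\"ormander's $L^2$ theorem \cite{H} gives, for each $t$,
\begin{equation}\label{energy}
\|Tf(t,\cdot)\|_2\lesssim\la^{-1/2}\|f\|_2.
\end{equation}
This also holds when the integration is over $3I_0$.

For $c\in I_0$ we use the coordinates $(t,y)$, where $y=\phi_\eta(t,x,c)$. Their Jacobian is comparable to $1$ in absolute value. Differentiation in $t$ at fixed $y$ is the field $X_c=\partial_t+v(z,c)\partial_x$, and
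\begin{equation}\label{transport}
X_c\phi_\eta(z,\eta)=-\phi_{x\eta}(z,\eta)\int_c^\eta\kappa(z,\eta')\,d\eta'.
\end{equation}

\subsection{Consequences of analyticity}
A set is \emph{definable} if it is globally subanalytic. Any set described by finitely many inequalities and quantifiers, using polynomials and functions analytic near a compact cube, is definable. A \emph{cell} will mean a set
\[
\{(t,y):\ y_-<y<y_+,\ t_-(y)<t<t_+(y)\}
\]
with $t_\pm$ continuous and monotone. The cell decomposition and monotonicity theorems give the following facts; see \cite[Chapter 3]{vdD} and \cite[Section 4]{DM}.
\begin{itemize}
\item[(D1)] The members of a definable family of subsets of $\R$ are unions of a uniformly bounded number of intervals and points.
\item[(D2)] The members of a definable family of bounded subsets of $\R^2$ are, up to null sets, disjoint unions of a uniformly bounded number of cells.
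\end{itemize}
Below, $G\subset\cQ$ always ranges over a fixed definable family. The point $c$ can be included among the parameters, so (D2) applies uniformly in all the coordinate systems $(t,y)$.

We also need a Bernstein inequality of a known kind (cf.\ \cite{RY}). A proof is given in Appendix \ref{app}.

\begin{lem}\label{bern}
Let $F(\varpi,\eta)$ be analytic near $0\in\R^N\times\R$. For $\varpi$ and intervals $I$ sufficiently close to $0$,
\[
\sup_{3I}|\partial_\eta^kF(\varpi,\cdot)|\le C_k|I|^{-k}\sup_I|F(\varpi,\cdot)|,\qquad k\ge0.
\]
\end{lem}

\subsection{The phase on a cell}
For $z,z'\in\cQ$, with coordinates $(t,y)$ and $(t',y')$, set
\[
g(\eta)=\phi_\eta(z,\eta)-\phi_\eta(z',\eta).
\]
Thus $g(c)=y-y'$.

\begin{lem}\label{geom}
Let $c\in I\subset I_0$, and let $z,z'$ lie in a cell $G$ such that $|\kappa|\le\ep$ on $G\times I$. Then
\begin{equation}\label{gup}
|g^{(k)}|\le C_k|I|^{1-k}\big(|y-y'|+\ep|t-t'|\big)\quad\text{on }3I,\qquad k\ge1.
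\end{equation}
If also $|\kappa|\ge\ep/2$ on $G\times I$, then
\begin{equation}\label{glow}
\ep|t-t'|\lesssim|g'(\eta)|+|y-y'|,\qquad\eta\in I.
\end{equation}
\end{lem}

\begin{proof}
We first join $z$ to $z'$ in $\overline G$ by a path that is monotone in both coordinates. As $u$ moves from $y$ to $y'$, take the point of $[t_-(u),t_+(u)]$ nearest to $t$, namely
\[
t+(t_-(u)-t)_+-(t-t_+(u))_+.
\]
The two positive parts start at zero and are nondecreasing along the motion. They cannot both be positive at $u=y'$, so one of them vanishes throughout. Hence this point moves monotonically, and its final position lies between $t$ and $t'$. We finish by moving to $t'$ with $y'$ fixed.

Differentiating \eqref{transport}, we obtain on $\overline G\times I$
\[
X_c\phi_{\eta\eta}=-\phi_{x\eta}\kappa+O(\ep|I|),\qquad\partial_y\phi_{\eta\eta}=O(1).
\]
Integration along the path gives $|g'|\lesssim|y-y'|+\ep|t-t'|$ on $I$. Lemma \ref{bern}, applied to $g'$ with parameters $(z,z',\omega)$, yields \eqref{gup}. Under the additional hypothesis, $X_c\phi_{\eta\eta}$ has constant sign and size comparable to $\ep$, because $|I|$ is small. The same integration then gives \eqref{glow}.
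\end{proof}

\section{Estimates for the localized pieces}\label{s:loc}

We will use the following consequence of integration by parts. Let $\psi$ be a bump function adapted to an interval of length comparable to $\ell$. If $|g|\gtrsim m$ and $|g^{(k)}|\lesssim m\ell^{-k}$, $1\le k\le3$, on its support, then
\begin{equation}\label{ibp}
\Big|\int e^{i\la(\phi(z,\eta)-\phi(z',\eta))}\psi(\eta)\,d\eta\Big|
\lesssim\ell(1+\la\ell m)^{-3}.
\end{equation}

\subsection{The $L^2$ estimate}

\begin{lem}\label{L2}
Let $c\in I\subset I_0$, and suppose $|\kappa|\le\ep$ on $G\times I$. Assume that for every $y_0$ the projection of $G\cap\{|y-y_0|\le\ep\}$ to the $t$-axis has measure at most $\tau$. Then
\[
\|T\|_{L^2(I)\to L^2(G)}\lesssim(\tau/\la)^{1/2}.
\]
\end{lem}

\begin{proof}
By (D2) we may assume that $G$ is a cell. Let $S$ have kernel $\mathbf 1_G(z)e^{i\la\phi}\psi(\eta)$, where $\psi$ is adapted to $3I$ and equals $1$ on $I$. Let $G_n=G\cap\{n\ep\le y<(n+1)\ep\}$. By \eqref{energy}, $\|\mathbf 1_{G_n}S\|^2\lesssim\tau/\la$. Since the $G_n$ are disjoint, the sum of the operators $\mathbf 1_{G_n}SS^*\mathbf 1_{G_{n'}}$ with $|n-n'|\le1$ has norm $O(\tau/\la)$.

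For the rest of $SS^*$ we have $|y-y'|\ge\ep\ge\ep|t-t'|$. As $g(c)=y-y'$ and $|I|$ is small, \eqref{gup} gives $|g|\ge|y-y'|/2$ on $3I$. By \eqref{ibp}, the kernel is $O(|I|(1+\la|I||y-y'|)^{-3})$. For fixed $y'$, the variable $t'$ ranges over a set of measure at most $\tau$. Schur's test therefore gives the bound $O(\tau/\la)$ again.
\end{proof}

\subsection{The estimate from curvature}
In this subsection we assume that
\begin{equation}\label{curv}
\ep/2\le|\kappa|\le\ep\quad\text{on }G\times I.
\end{equation}

\begin{lem}\label{bil}
If $f_1,f_2$ are supported in subintervals $I_1,I_2\subset I$ at distance $d>0$, then
\[
\|Tf_1\,Tf_2\|_{L^2(G)}\lesssim\la^{-1}(\ep d)^{-1/2}\|f_1\|_2\|f_2\|_2.
\]
\end{lem}

\begin{proof}
Suppose first that $f_k$ is supported within $\theta\ell$ of $c_k\in I$, where $\ell=|c_1-c_2|$ and $\theta$ is a small constant. Use the coordinates associated with $c=c_1$, and reduce to a cell by (D2). We apply Lemma \ref{geom} on the interval with endpoints $c_1,c_2$.

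Put $m=\max(|g(c_1)|,|g(c_2)|)$. Then $|y-y'|\le m$, and $\ell|g'(\eta)|\le2m$ for some $\eta$ between $c_1$ and $c_2$. By \eqref{glow},
\[
|y-y'|+\ep\ell|t-t'|\lesssim m.
\]
Hence \eqref{gup} gives $|g^{(k)}|\lesssim m\ell^{-k}$. If $\theta$ is small, it follows that $|g|\ge m/2$ on at least one of the intervals $|\eta-c_k|\le2\theta\ell$.

Let $\psi_k$ be adapted to these intervals, with $\psi_k=1$ on $\supp f_k$. Then $Tf_1Tf_2=S(f_1\otimes f_2)$, where $S$ has kernel
\[
e^{i\la(\phi(z,\eta_1)+\phi(z,\eta_2))}\psi_1(\eta_1)\psi_2(\eta_2).
\]
The kernel of $SS^*$ is a product of two integrals. We estimate one by \eqref{ibp} and the other trivially, obtaining
\[
|SS^*(z,z')|\lesssim\ell^2\big(1+\la\ell|y-y'|+\la\ep\ell^2|t-t'|\big)^{-3}.
\]
Schur's test gives $\|S\|^2\lesssim\la^{-2}(\ep\ell)^{-1}$.

In general, make a Whitney decomposition of $I_1\times I_2$ relative to the diagonal. This gives rectangles of the kind just treated, with $O(1)$ of them for each $\ell\sim2^kd$, $k\ge0$. Their bounds form a geometric series.
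\end{proof}

\begin{lem}\label{cs}
For $4<q<\infty$ and $q=3r'$, we have $\|T\|_{L^r(I)\to L^q(G)}\lesssim(\la^2\ep)^{-1/q}$.
\end{lem}

\begin{proof}
Let $M$ be the least constant such that $\int_G|Tf|^q\le M|E|^{q-3}$ whenever $E\subset I$ and $|f|\le\mathbf 1_E$. It is finite, since $|Tf|\le|E|$.

Divide $I$ into $K$ consecutive intervals, each meeting $E$ in measure $|E|/K$, and write $f=\sum f_n$ accordingly. Comparing all terms with the largest one, we find
\[
|Tf|\le3\max_n|Tf_n|+K\max_{|n-n'|\ge2}|Tf_n\,Tf_{n'}|^{1/2}.
\]
Nonadjacent intervals are at distance at least $|E|/K$. Lemma \ref{bil} and the bound $|Tf_n|\le|E|$ give
\[
\int_G|Tf_n\,Tf_{n'}|^{q/2}\le C_K(\la^2\ep)^{-1}|E|^{q-3}.
\]
Therefore $M\le6^qK^{4-q}M+C_K(\la^2\ep)^{-1}$. As $q>4$, a large fixed $K$ gives $M\lesssim(\la^2\ep)^{-1}$. This is the restricted estimate for all $4<q<\infty$. The Marcinkiewicz theorem gives the strong estimate, because $r<q$.
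\end{proof}

\subsection{Reduction to product sets}
For $\Omega\subset\cQ\times I_0$, let $T_\Omega$ have kernel $\mathbf 1_\Omega e^{i\la\phi}$. Set $\Omega_z=\{\eta:(z,\eta)\in\Omega\}$ and $G_I=\{z:I\subset\Omega_z\}$. The next lemma is a variant of the Christ--Kiselev lemma \cite{CK}. It requires no bound for the untruncated operator.

\begin{lem}\label{ck}
Let $1\le r<q<\infty$, and suppose each $\Omega_z$ is a union of at most $N$ intervals. Then
\[
\|T_\Omega\|_{r\to q}\lesssim N\sup_I\|T\|_{L^r(I)\to L^q(G_I)}.
\]
\end{lem}

\begin{proof}
Denote the supremum by $M$, and let $\|f\|_r=1$. By repeated bisection, partition $I_0$ into intervals $I_{n,k}$, $1\le k\le2^n$, each carrying $|f|^r$-mass $2^{-n}$. Up to a set of $|f|^r$-mass zero, each component of $\Omega_z$ is the disjoint union of the maximal intervals $I_{n,k}$ that it contains. There are at most two of these in each generation. Thus
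\[
|T_\Omega f|\le2N\sum_{n\ge0}\Big(\sum_k\mathbf 1_{G_{I_{n,k}}}|T(f\mathbf 1_{I_{n,k}})|^q\Big)^{1/q}.
\]
The $L^q$ norm of the right side is at most $2NM\sum_n2^{n(1/q-1/r)}$.
\end{proof}

\section{Multiscale decomposition and summation}\label{s:sum}

\begin{prop}\label{vertex}
Let $(i,j)$ be a type at the origin, and let $0<\gamma<1/(2i+j+4)$. Then
\[
\|T\|_{r\to q}\lesssim\la^{-(i+2)\gamma},\qquad
\frac1q=(i+1)\gamma,\quad\frac1{r'}=(i+j+3)\gamma.
\]
\end{prop}

\subsection{Decomposition along a chain of derivatives}
Let $n=i+j$, and choose $Z_1,\dots,Z_n\in\{X,Y\}$ realizing the type. Put $\kappa_0=\kappa$ and $\kappa_m=Z_m\kappa_{m-1}$. We may assume $|\kappa_n|\sim1$ on $\cQ\times I_0$. Then $\kappa$ is not identically zero, so its zero set is null. The complement is the disjoint union of the sets
\[
\Omega=\Big\{(z,\eta):\ \ep_m/2<\max_{l\le m}|\kappa_l(z,\eta)|\le\ep_m,\quad0\le m\le n\Big\},
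\]
indexed by dyadic numbers $\ep_0\le\dots\le\ep_n\sim1$. The sets $\Omega$ and the associated sets $G_I$ belong to fixed definable families. Put $\rho_m=\ep_{m-1}/\ep_m$, so that $\ep_0\sim\rho_1\cdots\rho_n$. If $\rho_m<1$, then
\begin{equation}\label{chain}
|\kappa_{m-1}|\le\ep_{m-1},\qquad|Z_m\kappa_{m-1}|>\ep_m/2\qquad\text{on }\Omega.
\end{equation}

Let $I$ be an interval with $G_I\ne\emptyset$. We claim that
\begin{equation}\label{steps}
\begin{aligned}
\|T\|_{L^\infty(I)\to L^\infty(G_I)}&\lesssim\rho_m&&\text{if }Z_m=Y,\\
\|T\|_{L^2(I)\to L^2(G_I)}&\lesssim(\rho_m/\la)^{1/2}&&\text{if }Z_m=X.
\end{aligned}
\end{equation}
By \eqref{energy}, we may assume that $\rho_m$ is small. In the first case, \eqref{chain} and the mean value theorem give $|I|\le4\rho_m$, which proves the claim.

In the second case, fix $c\in I$ and write $k(t,y)=\kappa_{m-1}(z,c)$. Then $\partial_tk=\kappa_m(z,c)$, and both $k$ and $\partial_tk$ are uniformly Lipschitz in $y$. If $(t,y)\in G_I$ and $|y-y_0|\le\ep_0\le\ep_{m-1}$, it follows that
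\[
|k(t,y_0)|\le C\ep_{m-1},\qquad|\partial_tk(t,y_0)|\ge\ep_m/2-C\ep_{m-1}\ge\ep_m/4.
\]
By (D1), the set of $t$ satisfying these inequalities has boundedly many components. Each has length $O(\rho_m)$. Lemma \ref{L2}, with $\ep=\ep_0$, now proves \eqref{steps}.

\subsection{Proof of Proposition \ref{vertex}}
Choose $s_1,\dots,s_n>0$. Let $\alpha$ be the sum of the $s_m$ with $Z_m=X$, and let $\beta$ be the sum of the others. Assume that $2\alpha+\beta+4\gamma<1$, and define
\[
1/\tilde q=\alpha+\gamma,\qquad1/\tilde r'=\alpha+\beta+3\gamma.
\]
The assumption says exactly that $\tilde r<\tilde q$.

Condition \eqref{curv} holds on $G_I\times I$ with $\ep=\ep_0$. We apply the Riesz--Thorin theorem, giving weight $2s_m$ to each $L^2$ bound and weight $s_m$ to each $L^\infty$ bound in \eqref{steps}. The remaining weight $1-2\alpha-\beta$ goes to Lemma \ref{cs}, with target exponent $(1-2\alpha-\beta)/\gamma>4$. By (D1) and Lemma \ref{ck}, we obtain
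\[
\|T_\Omega\|_{\tilde r\to\tilde q}\lesssim\la^{-\alpha}(\la^2\ep_0)^{-\gamma}\prod_m\rho_m^{s_m}.
\]

Let $|f|\le\mathbf 1_E$, and let $F\subset\cQ$. Put $R_m=\la|E||F|$ if $Z_m=X$, and $R_m=|E|$ if $Z_m=Y$. Since $\ep_0\sim\prod\rho_m$, the last estimate gives
\[
\int_F|T_\Omega f|\lesssim|E||F|\,(\la^2|E|^3|F|)^{-\gamma}
\prod_mR_m^{-\gamma}\Big(\frac{\rho_m}{R_m}\Big)^{s_m-\gamma}.
\]
For a small fixed $\delta>0$, all choices $s_m=\gamma\pm\delta$ are permitted, because $(2i+j+4)\gamma<1$. For each $\Omega$, choose the signs so that the last factor equals $\min(\rho_m/R_m,R_m/\rho_m)^\delta$. The sum over the dyadic numbers $\rho_m$ is then bounded independently of the $R_m$. Hence
\[
\int_F|Tf|\lesssim\la^{-(i+2)\gamma}|E|^{1-(i+j+3)\gamma}|F|^{1-(i+1)\gamma}.
\]
This is the required estimate in restricted weak type form, for all $\gamma$ in an open interval. Both $r$ and $q$ vary with $\gamma$, and $r<q$. The Marcinkiewicz theorem completes the proof. \qed

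\subsection{The upper bound in Theorem \ref{osc}}
Write $(A,B)=(1/q,1/r'-1/q)$. The range of the theorem is $A,B\ge0$, $2A+B<1$. In this triangle $\|T\|_{r\to q}\lesssim\la^{-A}$, by \eqref{energy} and the trivial bounds into $L^\infty$. Proposition \ref{vertex} improves this to $\la^{-A-\gamma}$ at every point $\gamma(i+1,j+2)$ of the triangle for which $(i,j)$ is a type.

By linear programming duality for \eqref{nu}, there are types $(i_l,j_l)$ and numbers $\gamma_l,A_0,B_0\ge0$ such that
\[
(A,B)=(A_0,B_0)+\sum_l\gamma_l(i_l+1,j_l+2),\qquad\sum_l\gamma_l=\nu(A,B).
\]
Dilate each nonzero summand until it has the same value of $2A+B$ as the point $(A,B)$. This expresses $(A,B)$ as a convex combination of points in the triangle. The Riesz--Thorin theorem gives the bound $\la^{-A-\nu(A,B)}$. All constants are uniform in small $\omega$.

\subsection{The lower bound in Theorem \ref{osc}}\label{s:lower}
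Take a minimizer in \eqref{nu}. We may assume $\theta_2\le1/2$, since $\theta_2=1/2$ already satisfies every constraint. Put $\tau=\la^{-\theta_1}$ and $\delta=\la^{-\theta_2}$. Then $\tau^i\delta^j\le(\la\tau\delta^2)^{-1}$ for every type $(i,j)$.

Let $(t,x(t),0)$ be the integral curve of $X$ through the origin. The Taylor coefficients of $\kappa(t,x(t),\eta)$ are $X^iY^j\kappa(0)/(i!j!)$. For a small constant $c$, absolute convergence of the series gives
\[
|\kappa(t,x(t),\eta)|\lesssim(\la\tau\delta^2)^{-1},\qquad|t|\le c\tau,\quad|\eta|\le c\delta.
\]
By \eqref{transport}, we have $|\phi_\eta(z,\eta)-\phi_\eta(0,\eta)|\lesssim c/(\la\delta)$ for $|\eta|\le c\delta$ and $z$ in
\[
F=\{|t|\le c\tau,\ |x-x(t)|\le c/(\la\delta)\}.
\]
Thus $f=e^{-i\la\phi(0,\eta)}\mathbf 1_{\{|\eta|\le c\delta\}}$ satisfies $|T_\la f|\gtrsim\delta$ on $F$. Consequently
\[
\|T_\la\|_{r\to q}\gtrsim\delta^{1/r'}\Big(\frac\tau{\la\delta}\Big)^{1/q}=\la^{-A-\theta_1A-\theta_2B}.
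\]
This proves Theorem \ref{osc}.

\section{Estimates near a turning point}\label{s:turn}

Let $w$ be a nondegenerate turning point, and let $\mathcal I$ be the ideal generated by $p_{\zeta_1},p_{\zeta_2}$. Then $\kappa\in\mathcal I^2$, $Y\mathcal I^k\subset\mathcal I^k$ and $X\mathcal I^k\subset\mathcal I^{k-1}$. Every type therefore has $i\ge2$. Since $Xp_\zeta=-p_{\zeta\zeta}p_z$ at $w$, we also have
\[
X^2\kappa(w)=2\det p_{\zeta\zeta}\,\langle p_{\zeta\zeta}p_z,p_z\rangle\ne0.
\]
Thus $\Gamma(w)$ has the single vertex $(3,2)$, and the exponent to be established is
\begin{equation}\label{turnexp}
\sigma_w(q)=\max\Big\{\frac14-\frac1{2q},\ \frac12-\frac4{3q}\Big\}.
\end{equation}

\subsection{Normal form and rescaling}
Let $\zeta=\zeta_*(z)$ solve $p_\zeta=0$. Choose analytic coordinates centered at the base point of $w$ in which $t=p(z,\zeta_*(z))$. Translate $\zeta$ by a differential $d\theta$ that agrees with $\zeta_*$ on $\{t=0\}$. Then $p$ and $p_\zeta$ vanish on $\{t=0,\zeta=0\}$, so
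\[
p=e\cdot\big(t+a(\zeta_1,x,\zeta_2)\big),\qquad e(0)\ne0,\quad a=O(|\zeta|^2).
\]
Nondegeneracy means that $a_{\zeta\zeta}(0)$ is invertible and $a_{\zeta_1\zeta_1}(0)\ne0$. After a shear $x\mapsto x+ct$ and dilations, the quadratic part of $a$ at $x=0$ is $\zeta_1^2\pm\zeta_2^2$.

The semiclassical Fourier transform in $t$ turns $t+\Op(a)$ into $-hD_s+\Op(a)$, where $s=\zeta_1$ is now a position variable. Lemma \ref{param} applies in the variables $(s,x)$. The cutoffs $\mathbf 1_{\{s>s'\}}$ become Fourier multipliers that are uniformly bounded on $L^q$, $1<q<\infty$. With $\la=1/h$, it follows that \eqref{reduction} and its converse hold with $\cE_b$ replaced by
\[
\cA f(t,x)=\la\iint e^{i\la(ts+\phi(s,x,\eta))}b(s,x,\eta)f(\eta)\,ds\,d\eta.
\]
By \eqref{eik}, $\phi=x\eta+O(|(s,\eta)|^3)$, and the cubic part at $x=0$ is
\[
\Theta(s,\eta)=s^3/3\pm s\eta^2.
\]
For $\omega=(\rho,x_0)$, define
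\[
\phi^\omega(s,x,\eta)=\rho^{-3}\big(\phi(\rho s,x_0+\rho^2x,\rho\eta)-x_0\rho\eta\big).
\]
This is analytic in all variables, including at $\rho=0$, and $\phi^0=x\eta+\Theta$.

On the strip $S=\R\times[0,1]$, consider
\[
\cB F(t,x)=\Lambda\iint e^{i\Lambda(ts+\phi^\omega(s,x,\eta))}b(s,x,\eta)F(\eta)\,ds\,d\eta.
\]
Here $\Lambda\ge1$, $\omega$ is small, and $b$ ranges over a bounded set of smooth functions supported in $|(s,\eta)|\le2$. Put
\[
\mu(r,q)=\frac12-\frac1q-\frac12\min\Big\{\frac1q,\frac1{r'}-\frac1q\Big\}.
\]

\begin{lem}\label{model}
Let $r<q$ and $q\ge r'$. Then $\|\cB\|_{L^r(\R)\to L^q(S)}\lesssim\Lambda^{\mu(r,q)}$ in each of the following cases:
\begin{itemize}
\item[(a)] $\Lambda=1$;
\item[(b)] $|s|\ge1/4$ on $\supp b$;
\item[(c)] $r=2$ and $|\eta|\ge1/4$ on $\supp b$.
\end{itemize}
\end{lem}

\begin{proof}
For large $|t|$, integration by parts in $s$ bounds the kernel by $C_N(\Lambda|t|)^{-N}$. This proves (a), and reduces the other cases to bounded $t$. By compactness, it suffices to work near one point $(t,x,s,\eta)$. We may assume $t+\Theta_s=0$ there, since otherwise the kernel is again negligible.

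The point then lies on the zero set $\Sigma_0$ of $t+\zeta_1^2\pm\zeta_2^2$, with $\zeta=(s,\eta)\ne0$. For this symbol,
\[
\kappa=8(\pm\zeta_1^2+\zeta_2^2),\qquad X\kappa=\mp16\zeta_1.
\]
So the point has type $(0,0)$ or $(1,0)$. In either case,
\begin{equation}\label{modelnu}
\nu(A,B)\ge\tfrac12\min(A,B).
\end{equation}

If $s\ne0$, then $\Theta_{ss}\ne0$. Stationary phase in $s$ expresses the piece as $\Lambda^{1/2}T_\Lambda$, with a uniformly smooth amplitude and a phase $\Phi^\omega(t,x,\eta)$ that is analytic in all variables. At $\omega=0$ we have $\Phi_z=(s,\eta)$, where $s$ is the critical point. Hence $\Phi_{x\eta}=1$ and $\Phi$ parametrizes $\Sigma_0$. The bound follows from Theorem \ref{osc}, Lemma \ref{same} and \eqref{modelnu}.

If $s=0$, we are in case (c). Write
\[
F(\eta)=(\Lambda/2\pi)^{1/2}\int e^{-i\Lambda y\eta}\check F(y)\,dy,\qquad\|\check F\|_2=\|F\|_2.
\]
Values of $y$ away from $x+\Theta_\eta$ contribute a kernel of size $O((\Lambda\langle y\rangle)^{-N})$. The Hessian $\Theta''$ is invertible because $s=0$ and $\eta\ne0$. Stationary phase in $(s,\eta)$ therefore gives $\Lambda^{1/2}T_\Lambda\check F$, with an analytic phase $\Phi^\omega(t,x,y)$. At $\omega=0$,
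\[
\Phi_z=(s,\eta),\qquad\nabla\Theta(s,\eta)=(-t,y-x).
\]
Thus $\partial_y\Phi_z=(\Theta'')^{-1}e_2\ne0$, and $\Phi$ again parametrizes $\Sigma_0$. We conclude as before, after interchanging $t$ and $x$.
\end{proof}

\subsection{Estimates for the dyadic pieces}
Let $\rho=\rho_k=2^k\la^{-1/3}$ and $\Lambda=\la\rho^3=8^k$, $k\ge0$. A smooth partition of unity in $(s,\eta)$ gives
\[
\cA=\cA_0+\sum_{k\ge1}(\cA_k'+\cA_k'').
\]
The amplitude of each piece is supported in $|(s,\eta)|\le2\rho_k$. In addition, $|s|\ge\rho_k/4$ for $\cA_k'$ and $|\eta|\ge\rho_k/4$ for $\cA_k''$.

Let $\cA_k$ denote any of these pieces. For $n\in\mathbb Z$ and $(t,x)\in S$,
\[
\cA_kf(\rho^2t,\rho^2(n+x))=\rho^{-1}\cB f_n(t,x),\qquad
f_n(\eta)=e^{i\Lambda n\eta}f(\rho\eta),
\]
where $\omega=(\rho,n\rho^2)$. Only small $\omega$ occur if the original amplitude has small support.

To sum in $n$, put $F_n=(1-\Lambda^{-2}\partial_\eta^2)^{-1}f_n$. Integration by parts gives $\cB f_n=\tilde\cB F_n$, where the amplitude of $\tilde\cB$ has the same support and satisfies the same kind of bounds. The maps $f(\rho\,\cdot)\mapsto F_n$ are contractions on $L^1$ and $L^\infty$. By Plancherel's theorem, $\sum_n\|F_n\|_2^2\lesssim\|f(\rho\,\cdot)\|_2^2$. Interpolation yields
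\[
\Big(\sum_n\|F_n\|_r^q\Big)^{1/q}\lesssim\rho^{-1/r}\|f\|_r,\qquad q\ge\max(r,r').
\]
By Lemma \ref{model}, we have $\|\cA_k\|_{r\to q}\lesssim\rho^{-1+4/q-1/r}\Lambda^{\mu(r,q)}$. Equivalently,
\begin{equation}\label{dyadic}
\|\cA_k\|_{r\to q}\lesssim\la^{e(r,q)}8^{k(\mu(r,q)-e(r,q))},\qquad
e(r,q)=\frac13\Big(1+\frac1r-\frac4q\Big).
\end{equation}
For $\cA_k''$ this is asserted only when $r=2$. Near $(r,q)=(2,10/3)$, and also for $r=2<q\le4$,
\begin{equation}\label{line}
\mu-e=\frac16\Big(\frac1r+\frac5q-2\Big).
\end{equation}
For $r=2$ and $q\ge4$, we have $\mu-e=-1/(6q)$.

\section{Completion of the proof}\label{s:end}

\subsection{Proof of Theorem \ref{main}}
Only the turning point case remains. For $10/3<q<\infty$, the bounds \eqref{dyadic} sum geometrically to $\la^{e(2,q)}=\la^{1/2-4/(3q)}$. Since $\|\cA\|_{2\to2}\lesssim1$, the upper bound for all other $q$ will follow from
\begin{equation}\label{endpoint}
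\|\cA\|_{2\to10/3}\lesssim\la^{1/10}.
\end{equation}

We use the following fact. Suppose that $q_0\ne q_1$, $2/q=1/q_0+1/q_1$, $d\ne0$, and
\[
\|g_k\|_{q_0}\le M_02^{kd}a_k,\qquad\|g_k\|_{q_1}\le M_12^{-kd}a_k.
\]
Then, for $1\le s\le\infty$,
\begin{equation}\label{real}
\Big\|\sum_kg_k\Big\|_{L^{q,s}}\lesssim(M_0M_1)^{1/2}\|(a_k)\|_{\ell^s}.
\end{equation}
This is real interpolation applied to the map $(c_k)\mapsto\sum c_kg_k/a_k$ on weighted $\ell^1$ spaces; see \cite[Theorems 5.3.1 and 5.6.1]{BL}.

For $g_k=\cA_k''f$, take $a_k=\|f\|_{L^2(\rho_k/4\le|\eta|\le2\rho_k)}$ and $s=q=10/3$. By \eqref{dyadic} and \eqref{line}, the hypotheses hold with $q_0,q_1$ on either side of $q$. Since $\|(a_k)\|_{\ell^q}\lesssim\|f\|_2$, this proves \eqref{endpoint} for $\sum\cA_k''$.

For $g_k=\cA_k'f$, take $a_k=\|f\|_r$ and $s=\infty$. We obtain
\[
\Big\|\sum_k\cA_k'f\Big\|_{L^{q,\infty}}\lesssim\la^{e(r,q)}\|f\|_r,\qquad\frac1r+\frac5q=2,
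\]
for all $r$ in a neighborhood of $2$. The Marcinkiewicz theorem gives the strong bound at $(2,10/3)$. The term $\cA_0$ is covered by \eqref{dyadic}, so \eqref{endpoint} holds.

We turn to the lower bound. As $X^2\kappa(w)\ne0$, there are points of type $(0,0)$ arbitrarily close to $w$, and $\chi=1$ near them. The lower bound already proved at such points gives the first exponent in \eqref{turnexp}.

For the second, take $b=1$ near $0$ and $\rho=\la^{-1/3}$. Let $f=\psi(\cdot/\rho)$, where $\psi\ge0$ is a bump function supported close to $0$. Define $\check\psi$ by $\int e^{its}\check\psi(t)\,dt=\psi(s)$. Then, with $\omega=(\rho,0)$,
\[
\iint\cA f(\rho^2t,\rho^2x)\check\psi(t)\psi(x)\,dt\,dx
=\rho^{-1}\iiint e^{i\phi^\omega}\psi(s)\psi(x)\psi(\eta)\,ds\,dx\,d\eta.
\]
The phase is small on the support, so the right side has modulus comparable to $\rho^{-1}$. H\"older's inequality gives
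\[
\|\cA f\|_q/\|f\|_2\gtrsim\rho^{-3/2+4/q}=\la^{1/2-4/(3q)}.
\]
This completes the proof. \qed

\subsection{Global estimates}
Let $u$ be a normalized $O(h)$ quasimode, microlocalized to a compact set on which Theorem \ref{main} applies at every point of $\Sigma$. The part of $u$ away from $\Sigma$ is $O(h)$ in $L^2$, and hence $O(1)$ in $L^q$. Since finitely many types generate $\Gamma(w)$, we have $\sigma_{w'}\le\sigma_w$ for $w'$ near $w$. Thus the maximum of $\sigma_w(q)$ is attained, and a finite partition of unity gives
\begin{equation}\label{global}
\|u\|_q\lesssim h^{-\max_w\sigma_w(q)}.
\end{equation}
In both applications below, the microlocalization is supplied by the functional calculus \cite[Chapter 14]{Z}.

Let $\varphi$ be a normalized Hermite eigenfunction with eigenvalue $\la$. Then $u(z)=\la^{1/2}\varphi(\la^{1/2}z)$ solves $Pu=0$, with $h=1/\la$ and $p=|\zeta|^2+|z|^2-1$. Each point of $\Sigma$ has type $(0,0)$ or is a nondegenerate turning point. Hence $\|\varphi\|_{10/3}=\la^{-1/5}\|u\|_{10/3}\lesssim\la^{-1/10}$, which is \eqref{hermite}.

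\begin{proof}[Proof of Corollary \ref{clusters}]
Take $h=1/\la$ and $P=hL-1$. By Euler's identity there are no turning points. Lower order terms change $Pu$ by $O(h)$, so \eqref{global} gives the upper bound for windows of any fixed length.

For the lower bound, apply Theorem \ref{main} at a point where $\sigma_w(q)=\sigma(q)$. We obtain a function $u$ and a microlocal cutoff $\Op(\tilde\chi)$ such that
\[
\|u\|_2+\|(L-\la)u\|_2\lesssim1,\qquad\|\Op(\tilde\chi)u\|_q\gtrsim\la^{\sigma(q)}.
\]
Put $u_k=\mathbf 1_{[\la+k,\la+k+1)}(L)u$, so that $\sum\langle k\rangle^2\|u_k\|_2^2\lesssim1$. The terms with $|k|>\la/2$ have total $L^2$ norm $O(1/\la)$, and contribute $O(\la^{-2/q})$ to $\|\Op(\tilde\chi)u\|_q$. By the upper bound and the Cauchy--Schwarz inequality, the terms with $C-1\le|k|\le\la/2$ contribute $O(C^{-1/2}\la^{\sigma(q)})$. For large $C$, the sum of the remaining terms must therefore have $L^q$ norm $\gtrsim\la^{\sigma(q)}$.
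\end{proof}

\appendix
\section{Proof of Lemma \ref{bern}}\label{app}

Write $F(\varpi,c+u)=\sum_lF_l(\varpi,c)u^l$. The ring of holomorphic germs in $(\varpi,c,u)$ is Noetherian, so the ideal $\mathcal J$ generated by all the $F_l$ is generated by some $F_0,\dots,F_d$. The germ $\sum_{l>d}F_lu^{l-d-1}$ lies in $\mathcal J+(u^n)$ for every $n$. By Krull's intersection theorem, it lies in $\mathcal J$. Hence, on a fixed complex neighborhood of the origin,
\[
F(\varpi,c+u)=\sum_{l\le d}F_lu^l+u^{d+1}\sum_{l\le d}F_le_l,
\]
where the $e_l$ are bounded and holomorphic.

Let $c$ be the center of $I$, and put $M=\max_{l\le d}|F_l(\varpi,c)||I|^l$. The supremum of the modulus of the first sum is comparable to $M$, both on the real interval $|u|\le|I|/2$ and on the complex disc $|u|\le2|I|$. The second term is $O(|I|M)$ on that disc. For small $I$, the supremum of $|F|$ on the disc is therefore at most $C\sup_I|F|$. Cauchy's inequalities give the lemma. \qed

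\end{document}
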